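\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{intropairs}{Corollary \ref{cor:pairs}}
\newtheorem*{introcones}{Corollary \ref{cor:cones}}
\newtheorem*{introBG}{Proposition \ref{prop:BG}}
\newtheorem*{introsub}{Proposition \ref{prop:sub}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\AN}{\dim_{\rm AN}}
\newcommand{\BG}{\mathrm{BG}}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Assouad--Nagata dimension of finitely presented groups]{Assouad--Nagata dimension of finitely presented groups}
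\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the pairs that occur as the asymptotic dimension and the Assouad--Nagata dimension of a finitely presented group. They are $(0,0)$, $(1,1)$, and all $(k,l)$ with $2\leq k\leq l\leq\infty$. We also obtain two-dimensional groups whose asymptotic cones have any prescribed finite dimension $m\geq 2$, and a finitely presented subgroup of infinite Assouad--Nagata dimension in a product of two hyperbolic groups.
\end{abstract}

\maketitle

\section{Introduction}

The dimension of a topological space can be read off from the overlaps that its fine covers are forced to have. Gromov \cite{Gro} moved this idea to the large scale. A metric space has \emph{asymptotic dimension} at most $n$ if, for every $r$, it can be colored with $n+1$ colors so that the monochromatic $r$--connected pieces are uniformly bounded. Requiring the bound to be linear in $r$ gives the \emph{Assouad--Nagata dimension} \cite{Ass,LS}. Both are quasi-isometry invariants, and $\asdim\leq\AN$. The relation between them has been studied by Dranishnikov--Smith \cite{DS}, Brodskiy--Dydak--Levin--Mitra \cite{BDLM}, Dydak--Higes \cite{DH}, and others.

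The two dimensions agree for hyperbolic groups \cite{BL} and for polycyclic groups \cite{HP}. Nowak \cite{Now} found finitely generated groups for which the first is finite and the second is infinite (see also \cite{BDL}). Sledd \cite{Sle} realized every pair $(k,l)$ with $4\leq k\leq l\leq\infty$ by a finitely generated group. These constructions use wreath products or infinite small cancellation presentations, and they do not give finitely presented groups. The question of whether the two dimensions agree for finitely presented groups, which we believe is due to Dranishnikov (compare \cite{DS}), has to our knowledge remained open.

We show that they do not agree, and we find all the ways in which they can differ.

\begin{intropairs}
There is a finitely presented group $G$ with $\asdim G=k$ and $\AN G=l$ if and only if $(k,l)=(0,0)$, $(k,l)=(1,1)$, or $2\leq k\leq l\leq\infty$.
\end{intropairs}

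The cases $k\in\{2,3\}$ and $k<l<\infty$ lie outside Sledd's range, and seem to be new even for finitely generated groups.

The Assouad--Nagata dimension of a group bounds the dimension of its asymptotic cones \cite{DH}. Our groups show that, for finitely presented groups, neither the asymptotic dimension nor the geometric dimension gives any such bound.

\begin{introcones}
For each integer $m\geq2$ there is a finite aspherical $2$--complex whose fundamental group has asymptotic dimension $2$ and has all its asymptotic cones of covering dimension $m$. Each cone contains an isometric copy of $(\R^m,\|\cdot\|_1)$.
\end{introcones}

Tselekidis \cite{Tse} proved that one-relator groups have asymptotic dimension at most $2$. This theorem has no version with linear control.

\begin{introBG}
The Baumslag--Gersten one-relator group has asymptotic dimension $2$ and infinite Assouad--Nagata dimension.
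\end{introBG}

Asymptotic dimension cannot increase on passing to a subgroup. Sledd \cite{Sle} showed that Assouad--Nagata dimension can increase on passing to a finitely generated subgroup. The same happens among finitely presented groups.

\begin{introsub}
There is a hyperbolic group $\Gamma$ such that $\Gamma\times\Gamma$, which has finite Assouad--Nagata dimension, contains a finitely presented subgroup of infinite Assouad--Nagata dimension.
\end{introsub}

The main construction rests on an idea of Brady and Tran \cite{BT1}. They distort the difference of two generators of $\Z^2$ while leaving the generators undistorted, so that two different geodesics stay a sublinear distance apart. They then feed these geodesics into a tower of HNN extensions, modeled on that of Macura \cite{Mac}, to obtain new divergence functions. We use the same device to place a flat at sublinear distance from a free subgroup. A new stable letter that centralizes the free subgroup then produces an approximate flat of one higher dimension, and does not raise the asymptotic dimension. As in \cite{BT2}, it is convenient to allow a distorted free subgroup in place of a distorted cyclic one.

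\section{Definitions and statement of results}

\begin{conv}
A group with finite generating set $S$ carries the left-invariant word metric $d$, and $|g|_S=d(1,g)$. We write $[g,h]=ghg^{-1}h^{-1}$. The standard basis of $\Z^m$ is $e_1,\dots,e_m$.
\end{conv}

\begin{defn}[The two dimensions]
Let $X$ be a metric space. An \emph{$r$--chain} is a finite sequence of points in which consecutive terms are at distance at most $r$. The \emph{$r$--components} of $U\subset X$ are the classes of the relation of being joined by an $r$--chain in $U$.

A function $D\colon[1,\infty)\to(0,\infty)$ is an \emph{$n$--dimensional control function} for $X$ if, for each $r\geq1$, the space $X$ is a union of $n+1$ sets all of whose $r$--components have diameter at most $D(r)$. The \emph{asymptotic dimension} $\asdim X$ is the least $n$ for which such a function exists. The \emph{Assouad--Nagata dimension} $\AN X$ is the least $n$ for which one of the form $D(r)=cr$ exists. If there is no such $n$, the dimension is $\infty$.
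\end{defn}

Strictly speaking, $\AN$ is the asymptotic Assouad--Nagata dimension. For word metrics it equals the usual one. We use the following standard facts without comment (see \cite{BD,LS}). Both dimensions are monotone under quasi-isometric embeddings and subadditive under direct products. They equal $k$ on $\Z^k$ and are at most $1$ on trees. Asymptotic dimension is also monotone under passage to subgroups.

We need four further results from the literature.

\begin{thm}\label{thm:quoted}
\leavevmode
\begin{enumerate}
\item \cite{BDLM} If $1\to N\to G\to Q\to1$ is exact and $G$ is finitely generated, then $\AN G\leq\AN(N,d)+\AN Q$, where $d$ is the restriction to $N$ of a word metric on $G$.
\item \cite{Dra} For finitely generated groups $A,B$ with a common subgroup $C$,
\[\asdim(A*_CB)\leq\max\{\asdim A,\ \asdim B,\ \asdim C+1\}.\]
\item \cite{FW} A finitely presented group of asymptotic dimension at most $1$ is virtually free.
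\item \cite{DH} Every asymptotic cone of a metric space $X$ has covering dimension at most $\AN X$.
\end{enumerate}
\end{thm}

The input to our construction is a group with a suitably distorted free subgroup. The next definition adapts the extrinsic distance function of \cite{BT1}.

\begin{defn}[Admissible pair]\label{def:adm}
Let $H$ be a finitely presented group with finite generating set $T$. Suppose that $a_1,\dots,a_m\in T$, where $m\geq2$, freely generate a subgroup $E$. Let $\chi=(\chi_1,\dots,\chi_m)\colon E\to\Z^m$ record the exponent sums. For $2\leq j\leq m$ and $k\in\Z$, choose $w_j(k)\in E$ of least $T$--length subject to $\chi(w_j(k))=ke_j$. The \emph{extrinsic distance function} is
\[f(R)=\max\{\,|w_j(k)|_T : 2\leq j\leq m,\ |k|\leq R\,\}.\]
The pair $(H,E)$ is \emph{admissible of rank $m$} if $\chi_1$ extends to a homomorphism $H\to\Z$ and $f(R)/R\to0$ as $R\to\infty$.
\end{defn}

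\begin{ex}\label{ex:cyclic}
Let $H'$ be a finitely presented group with a distorted infinite cyclic subgroup $\langle c\rangle$. Let $H$ be the free product of $\langle a_1\rangle\cong\Z$ with $m-1$ copies of $H'$, and let $a_2,\dots,a_m$ be the copies of $c$. Then $(H,E)$ is admissible.
\end{ex}

\begin{ex}\label{ex:free}
Let $H=E\rtimes\Lambda$, where $\Lambda$ is free on $s_2,\dots,s_m$ and
\[s_ja_1s_j^{-1}=a_1a_j,\qquad s_ja_is_j^{-1}=a_i\quad(i\geq2).\]
Let $T$ consist of the $a_i$ and the $s_j$. Then $\chi_1$ extends to $H$, with $\chi_1(s_j)=0$. Given $k\geq1$, put $p=\lfloor\sqrt k\rfloor$ and write $k=pq+l$ with $0\leq l<p$, so that $q\leq p+2$. The element
\[s_j^pa_1^qs_j^{-p}a_1^{-q}a_j^l=(a_1a_j^p)^qa_1^{-q}a_j^l\]
lies in $E$, has image $ke_j$ under $\chi$, and has $T$--length at most $5p+3$. Taking inverses handles negative $k$. Hence $f(R)\leq8\sqrt R$, and $(H,E)$ is admissible.
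\end{ex}

\begin{main}
Let $(H,E)$ be an admissible pair of rank $m$. Put $G_1=H$ and $E_1=E$. For $2\leq j\leq m$ define
\begin{align*}
G_j&=\langle\,G_{j-1},t_j\mid [t_j,g]=1\text{ for all }g\in E_{j-1}\,\rangle,\\
E_j&=\langle a_1,\ a_2t_2,\dots,a_jt_j,\ a_{j+1},\dots,a_m\rangle\leq G_j.
\end{align*}
Then, for $2\leq j\leq m$, the group $G_j$ is finitely presented and its dimensions are as follows. In the second row, $\Lambda$ is any finitely generated free group.
\begin{center}
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|c|c|}
\hline
$H$ & $\asdim G_j$ & $\AN G_j$\\
\hline\hline
arbitrary & $\max\{2,\asdim H\}$ & between $j$ and $\AN H+j-1$\\
\hline
$E\rtimes\Lambda$ & $2$ & $j$\\
\hline
\end{tabular}
\end{center}
\end{main}

Finite presentability and the asymptotic dimension are treated in Proposition~\ref{prop:asdim}. The upper bounds on $\AN G_j$ are Proposition~\ref{prop:upper}, which also shows that $\asdim H\leq2$ in the second row. The lower bound is Proposition~\ref{prop:lower}. The groups of infinite Assouad--Nagata dimension are treated separately in Section~\ref{sec:infinite}.

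\begin{cor}\label{cor:pairs}
There is a finitely presented group $G$ with $\asdim G=k$ and $\AN G=l$ if and only if $(k,l)=(0,0)$, $(k,l)=(1,1)$, or $2\leq k\leq l\leq\infty$.
\end{cor}

\begin{proof}
We always have $k\leq l$. If $k\leq1$, then $G$ is virtually free by Theorem~\ref{thm:quoted}(3). It is then finite, with $k=l=0$, or quasi-isometric to an unbounded tree, with $k=l=1$. So no other pairs occur.

The trivial group and $\Z$ realize $(0,0)$ and $(1,1)$. Thompson's group $F$ is finitely presented and contains $\Z^n$ for all $n$, so it realizes $(\infty,\infty)$.

Suppose $2\leq k\leq l<\infty$, and put $m=l-k+2$. Apply the Main Theorem to Example~\ref{ex:free}, and let $G=G_m\times\Z^{k-2}$. Then $\asdim G\leq k$ and $\AN G\leq l$. The first inequality is an equality because $G$ contains $\langle a_1,t_2\rangle\times\Z^{k-2}\cong\Z^k$. The second is an equality by Proposition~\ref{prop:lower}.

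Finally, suppose $2\leq k<\infty$ and $l=\infty$. Let $G=\BG*\Z^k$, where $\BG$ is the group in Proposition~\ref{prop:BG}. Theorem~\ref{thm:quoted}(2) gives $\asdim G=k$. The free factor $\BG$ is undistorted, so $\AN G=\infty$.
\end{proof}

\begin{cor}\label{cor:cones}
For each integer $m\geq2$ there is a finite aspherical $2$--complex whose fundamental group has asymptotic dimension $2$ and has all its asymptotic cones of covering dimension $m$. Each cone contains an isometric copy of $(\R^m,\|\cdot\|_1)$.
\end{cor}

\begin{proof}
Take the group $G_m$ obtained from Example~\ref{ex:free}. Here $H$ is a multiple HNN extension of a free group along finitely generated subgroups, so it has a finite $2$--dimensional classifying space. By Proposition~\ref{prop:asdim}, so does $G_m$.

Consider an asymptotic cone with scaling sequence $d_n\to\infty$. By homogeneity we may base it at the identity. Let $\Phi_m$ be the map in Lemma~\ref{lem:flat}, where in this example $L=1$. Send $x\in\R^m$ to the sequence $\bigl(\Phi_m(\lfloor d_nx\rfloor)\bigr)$, taking integer parts coordinatewise. Since $f(R)/R\to0$, the lemma shows that this is an isometric embedding of $(\R^m,\|\cdot\|_1)$ in the cone. So the cone has dimension at least $m$. It has dimension at most $m$ by the Main Theorem and Theorem~\ref{thm:quoted}(4).
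\end{proof}

\begin{rem}
The inequality in Theorem~\ref{thm:quoted}(2) fails for $\AN$. In the second row of the table, $G_3$ is an amalgam of two groups of Assouad--Nagata dimension $2$ over a finitely generated free group, and $\AN G_3=3$.
\end{rem}

\begin{rem}
Sledd's theorem also prescribes the Assouad--Nagata dimension of a subgroup. For finitely presented groups we obtain only the extreme case, in Proposition~\ref{prop:sub}. We also do not know whether $\asdim$ and $\AN$ can differ for a CAT(0) group.
\end{rem}

\section{Algebraic and geometric properties of the groups $G_j$}

Fix an admissible pair $(H,E)$ of rank $m$. We give $G_j$ the generating set $S_j=T\cup\{t_2,\dots,t_j\}$. Killing $t_j$ defines a retraction $G_j\to G_{j-1}$, so we may regard $G_{j-1}$ as a subgroup of $G_j$.

We first show that each $E_j$ is a twisted copy of $E$.

\begin{lem}\label{lem:iota}
For $1\leq j\leq m$, the formula
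\[\iota_j(w)=w\,t_2^{\chi_2(w)}\cdots t_j^{\chi_j(w)}\]
defines an isomorphism $\iota_j\colon E\to E_j$. In particular $E_j$ is free of rank $m$.
\end{lem}

\begin{proof}
The map $\iota_1$ is the identity. For $j\geq2$ we have $\iota_j(w)=\iota_{j-1}(w)t_j^{\chi_j(w)}$. By induction $\iota_{j-1}$ is an isomorphism onto $E_{j-1}$, which commutes with $t_j$. Hence $\iota_j$ is a homomorphism. It takes $a_1,\dots,a_m$ to the given generators of $E_j$. It is injective because its composition with the retraction $G_j\to G_{j-1}$ is $\iota_{j-1}$.
\end{proof}

The group $G_j$ has two decompositions. The first controls $\asdim$ and the second controls $\AN$.

\begin{lem}\label{lem:split}
For $2\leq j\leq m$ we have
\[G_j=G_{j-1}*_{E_{j-1}}\bigl(E_{j-1}\times\langle t_j\rangle\bigr)\qquad\text{and}\qquad G_j=N_j\rtimes G_{j-1},\]
where $N_j$ is a free group with a basis that is permuted by $G_{j-1}$.
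\end{lem}

\begin{proof}
The first decomposition is a rewriting of the presentation. For the second, let $N_j$ be free on the set of cosets $G_{j-1}/E_{j-1}$, with $G_{j-1}$ acting by left multiplication. Sending $t_j$ to the trivial coset defines a homomorphism $G_j\to N_j\rtimes G_{j-1}$ that is the identity on $G_{j-1}$. Sending $gE_{j-1}$ to $gt_jg^{-1}$ defines its inverse.
\end{proof}

\begin{prop}\label{prop:asdim}
For $2\leq j\leq m$, the group $G_j$ is finitely presented and $\asdim G_j=\max\{2,\asdim H\}$. If $H$ has a finite $2$--dimensional classifying space, then so does $G_j$.
\end{prop}

\begin{proof}
Since $E_{j-1}$ is finitely generated, each step adds finitely many relators. Since it is free, Lemma~\ref{lem:split} and Theorem~\ref{thm:quoted}(2) give $\asdim G_j\leq\max\{\asdim G_{j-1},2\}$. This proves the upper bound by induction. The lower bound holds because $G_j$ contains $H$ and $\langle a_1,t_2\rangle\cong\Z^2$.

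For the last claim, attach the product of an $m$--petal rose and an interval to a classifying space for $G_{j-1}$, gluing both ends by a map that represents the inclusion of $E_{j-1}$. The result is a graph of aspherical spaces with injective edge maps, so it is a classifying space for $G_j$. The new cells have dimension at most $2$.
\end{proof}

The last lemma of this section shows that the stable letters are undistorted and independent. Extend $\chi_1$ to $H$, and let $L=\max\{|\chi_1(g)|:g\in T\}\geq1$.

\begin{lem}\label{lem:theta}
There is a homomorphism $\theta\colon G_j\to\Z^j$ with $\theta(h)=\chi_1(h)e_1$ for $h\in H$ and $\theta(t_i)=e_i$ for $2\leq i\leq j$. It satisfies $\|\theta(g)\|_1\leq L|g|_{S_j}$ for all $g\in G_j$.
\end{lem}

\begin{proof}
Every relator added to those of $H$ is a commutator, so $\theta$ exists. The inequality holds on generators, and hence in general.
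\end{proof}

\section{The Assouad--Nagata dimension of $G_j$}

\subsection{The upper bound}

We will apply Theorem~\ref{thm:quoted}(1) to extensions with free kernel. The kernel has to be measured in the metric of the ambient group, in which it may be far from a tree. Indeed, Lemma~\ref{lem:flat} below places approximate $j$--dimensional flats inside the free group $E_j$. The next lemma gives a condition that prevents this. It is a discrete form of the bounded turning condition, and the proof adapts the usual coloring of a tree by alternating layers.

\begin{lem}\label{lem:tree}
Let $N$ be a free group on a possibly infinite basis $\B$, and let $d$ be a left-invariant metric on $N$. Suppose there is $\lambda\geq1$ such that $d(1,u)\leq\lambda\,d(1,w)$ whenever $u$ is a prefix of the reduced word $w$. Then $\AN(N,d)\leq1$.
\end{lem}

\begin{proof}
Write $[v,w]$ for the vertex set of the arc from $v$ to $w$ in the Cayley tree of $(N,\B)$. Let $D(v,w)$ be the $d$--diameter of $[v,w]$. Since $[u,w]\subset[u,v]\cup[v,w]$, the function $D$ is a metric. The hypothesis and left invariance give $d\leq D\leq2\lambda d$. So it suffices to prove the lemma for $D$, which has the advantage of not increasing when we pass to a subarc.

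Fix $r\geq1$ and root the tree at $1$. We mark vertices recursively. The root is marked. Any other vertex $v$ is marked if and only if $D(u,v)>r$, where $u$ is the last marked vertex of $[1,v]\setminus\{v\}$. For each $v$, list the marked vertices of $[1,v]$ in order as $\alpha_0(v),\dots,\alpha_{k(v)}(v)$, and call the last one $\alpha(v)$. Then
\[D(\alpha(v),v)\leq r\qquad\text{and}\qquad D(\alpha_i(v),\alpha_{i+1}(v))>r.\]
Color $v$ by the parity of $k(v)$.

Suppose that $v$ and $v'$ have the same color and $D(v,v')\leq r$. Let $z$ be the last vertex common to $[1,v]$ and $[1,v']$. The arc $[z,v]$ lies in $[v,v']$, so it contains at most one marked vertex. Thus $k(v)-k(z)\in\{0,1\}$, and the same holds for $v'$. By parity, $k(v)=k(v')$; call this number $k$. There are two cases.
\begin{enumerate}
\item If $k(z)=k$, then $\alpha(v)=\alpha(v')$.
\item If $k(z)=k-1$, then $\alpha_{k-1}(v)=\alpha(z)=\alpha_{k-1}(v')$. Moreover $\alpha(v)\in[z,v]$, so
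\[D(\alpha_{k-1}(v),\alpha(v))\leq D(\alpha(z),z)+D(z,v)\leq2r.\]
\end{enumerate}

Now let $Z$ be an $r$--component of one color. The function $k$ is constant on $Z$. If $\alpha$ is also constant on $Z$, then $Z$ has diameter at most $2r$. Otherwise $k\geq1$, and in both cases above $\alpha_{k-1}(v)=\alpha_{k-1}(v')$. So $\alpha_{k-1}$ takes a single value $\beta$ on $Z$. Given $v\in Z$, follow an $r$--chain in $Z$ from $v$ until $\alpha$ first changes. That step is of type (2), so $D(\beta,\alpha(v))\leq2r$, and hence $D(\beta,v)\leq3r$. Therefore $6r$ is a $1$--dimensional control function for $(N,D)$.
\end{proof}

The following lemma verifies the prefix condition in the two situations we need: free kernels of finite rank, and free kernels whose basis is permuted.

\begin{lem}\label{lem:ext}
Let $G=N\rtimes Q$ be finitely generated, with $N$ free on a basis $\B$. Let $S_Q$ be a finite symmetric generating set of $Q$. Suppose that for each $q\in S_Q$ we have $qbq^{-1}\in\B$ for all but finitely many $b\in\B$. Then $\AN G\leq\AN Q+1$.
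\end{lem}

\begin{proof}
Choose a finite set $\B_0\subset\B$ such that $S=\B_0\cup S_Q$ generates $G$. Call $(q,b)\in S_Q\times\B$ \emph{exceptional} if $qbq^{-1}\notin\B$. There are finitely many exceptional pairs. Let $\kappa\geq0$ bound $|u|_S$ for all prefixes $u$ of the reduced words $qb^{\pm1}q^{-1}$ with $(q,b)$ exceptional.

For $w\in N$ put $\mu(w)=\max\{|u|_S:u\in[1,w]\}$, with arcs taken in the Cayley tree of $(N,\B)$. If $b\in\B_0^{\pm1}$, then $[1,bw]\subset\{1\}\cup b[1,w]$. Hence
\begin{equation}\label{eq:b}
\mu(bw)\leq\mu(w)+1.
\end{equation}

Let $q\in S_Q$ and $w\neq1$. The arc $[1,qwq^{-1}]$ lies in the union of the arcs $[quq^{-1},qu'q^{-1}]$, where $u$ and $u'=ub^{\pm1}$ run over consecutive prefixes of $w$. If $(q,b)$ is not exceptional, such an arc is a single edge. If it is exceptional, every vertex of the arc is within $\kappa$ of $quq^{-1}$ in $G$. Hence
\begin{equation}\label{eq:q}
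\mu(qwq^{-1})\leq\mu(w)+2+\kappa,
\end{equation}
and this is trivially true for $w=1$ as well.

Write each $g\in G$ as $\nu(g)\bar g$ with $\nu(g)\in N$ and $\bar g\in Q$. Then $\nu(bg)=b\,\nu(g)$ for $b\in\B_0^{\pm1}$, and $\nu(qg)=q\,\nu(g)\,q^{-1}$ for $q\in S_Q$. Induction on $|g|_S$, using \eqref{eq:b} and \eqref{eq:q}, gives $\mu(\nu(g))\leq(\kappa+2)|g|_S$. For $g\in N$ this is the hypothesis of Lemma~\ref{lem:tree} for the metric induced from $G$, with $\lambda=\kappa+2$. So $N$ has Assouad--Nagata dimension at most $1$ in that metric, and Theorem~\ref{thm:quoted}(1) completes the proof.
\end{proof}

\begin{prop}\label{prop:upper}
For $2\leq j\leq m$ we have $\AN G_j\leq\AN H+j-1$. If $H=E\rtimes\Lambda$ with $\Lambda$ finitely generated and free, then $\AN H\leq2$ and $\AN G_j\leq j$.
\end{prop}

\begin{proof}
Lemmas~\ref{lem:split} and~\ref{lem:ext} give $\AN G_j\leq\AN G_{j-1}+1$, which proves the first claim.

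Suppose $H=E\rtimes\Lambda$. Then $G_2=E\rtimes(\Lambda*\langle t_2\rangle)$, with $t_2$ acting trivially on $E$. Since $E$ has finite rank, Lemma~\ref{lem:ext} applies to both $H$ and $G_2$, and in each case the quotient is free. So both have Assouad--Nagata dimension at most $2$. The remaining $j-2$ steps of the tower each add at most $1$.
\end{proof}

\subsection{The lower bound}

\subsubsection{Strategy}
Consider Example~\ref{ex:cyclic}. The commuting elements $t_j$ and $a_jt_j$ are undistorted, but their difference $a_j$ is distorted. This is the plane of Brady and Tran: the points $t_j^k$ and $(a_jt_j)^k$ are a sublinear distance apart.

Suppose that $E_{j-1}$ contains an approximate flat of dimension $j-1$. Its product with $\langle t_j\rangle$ is an approximate flat of dimension $j$. Replacing $t_j^k$ by $(a_jt_j)^k$ moves it by a sublinear amount and puts it inside the free group $E_j$, where the next stable letter can centralize it. Sublinear errors are enough to destroy linear control, although they are invisible to the asymptotic dimension.

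\subsubsection{Details}

\begin{defn}[Grid]
An \emph{$n$--dimensional grid} in a metric space $X$ is a map $\Phi\colon\{0,\dots,R\}^n\to X$, where $R\geq1$. Its \emph{mesh} is the maximum of $d(\Phi(p),\Phi(q))$ over pairs with $\|p-q\|_1=1$. Its \emph{width} is the minimum of $d(\Phi(p),\Phi(q))$ over pairs with $\|p-q\|_\infty=R$.
\end{defn}

The next lemma is a standard way to bound dimension from below; compare \cite{BDL}.

\begin{lem}\label{lem:grid}
If $X$ has $n$--dimensional grids for which $\mathrm{width}/(\mathrm{mesh}+1)$ is arbitrarily large, then $\AN X\geq n$.
\end{lem}

\begin{proof}
We use the Hex theorem \cite{Gal}: if $\{0,\dots,R\}^n$ is covered by $n$ sets, then one of them contains a sequence that joins two opposite faces and whose consecutive terms are at $\ell^\infty$--distance $1$.

Suppose that $cr$ is an $(n-1)$--dimensional control function for $X$, and let $\Phi$ be a grid of mesh $\mu$. Pull back by $\Phi$ the cover of $X$ for $r=n(\mu+1)$. The image of the sequence given by the Hex theorem is an $r$--chain in one set of the cover. So the width of $\Phi$ is at most $cn(\mu+1)$, contrary to the hypothesis.
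\end{proof}

We now construct the approximate flats. Put $w_1(k)=a_1^k$, and recall the elements $w_j(k)$ for $j\geq2$ from Definition~\ref{def:adm}. Define $\Phi_j\colon\Z^j\to E_j$ by
\[\Phi_j(p_1,\dots,p_j)=\iota_j\bigl(w_1(p_1)w_2(p_2)\cdots w_j(p_j)\bigr).\]

\begin{lem}\label{lem:flat}
Let $1\leq j\leq m$, and let $p,q\in\Z^j$ satisfy $\|p\|_\infty,\|q\|_\infty\leq R$. Then, in the word metric of $G_j$,
\[\frac1L\|p-q\|_1\;\leq\;d\bigl(\Phi_j(p),\Phi_j(q)\bigr)\;\leq\;\|p-q\|_1+2(j-1)f(R).\]
\end{lem}

\begin{proof}
The element $w=w_1(p_1)\cdots w_j(p_j)$ has $\chi_i(w)=p_i$ for $i\leq j$. So $\Phi_j(p)=w\,t_2^{p_2}\cdots t_j^{p_j}$ and $\theta(\Phi_j(p))=p$. The left inequality now follows from Lemma~\ref{lem:theta}.

We prove the right inequality by induction on $j$. It is clear for $j=1$. Let $j\geq2$, and write $p=(p',p_j)$ and $q=(q',q_j)$. Since $\chi_j$ vanishes on $w_1(p_1)\cdots w_{j-1}(p_{j-1})$, the image of this element under $\iota_j$ is $\Phi_{j-1}(p')$. Since $\chi_2,\dots,\chi_{j-1}$ vanish on $w_j(p_j)$, this element is fixed by $\iota_{j-1}$. It therefore lies in $E_{j-1}$ and commutes with $t_j$. Hence
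\[\Phi_j(p)=\Phi_{j-1}(p')\,t_j^{p_j}\,w_j(p_j).\]
The element $t_j$ also commutes with $\Phi_{j-1}(p')$ and $\Phi_{j-1}(q')$, which lie in $E_{j-1}$. So
\[\Phi_j(p)^{-1}\Phi_j(q)=w_j(p_j)^{-1}\cdot\Phi_{j-1}(p')^{-1}\Phi_{j-1}(q')\cdot t_j^{q_j-p_j}\cdot w_j(q_j).\]
The first and last factors have length at most $f(R)$, and the third has length at most $|p_j-q_j|$. By induction the second has length at most $\|p'-q'\|_1+2(j-2)f(R)$. Adding these bounds proves the lemma.
\end{proof}

\begin{prop}\label{prop:lower}
For $2\leq j\leq m$ and $i\geq0$ we have $\AN(G_j\times\Z^i)\geq j+i$.
\end{prop}

\begin{proof}
Restrict $\Phi_j\times\mathrm{id}\colon\Z^{j+i}\to G_j\times\Z^i$ to $\{0,\dots,R\}^{j+i}$. By Lemma~\ref{lem:flat}, this grid has width at least $R/L$ and mesh at most $1+2(j-1)f(R)$. Since $f(R)/R\to0$, Lemma~\ref{lem:grid} applies.
\end{proof}

\section{Infinite Assouad--Nagata dimension}\label{sec:infinite}

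In the two groups of this section, distortion produces grids of sublinear mesh in all dimensions at once.

The first is the Baumslag--Gersten group \cite{Bau}
\[\BG=\langle a,t,b\mid tat^{-1}=a^2,\ bab^{-1}=t\rangle.\]
Eliminating $t$ gives a one-relator presentation. Our grids are the lamp cubes that Brodskiy, Dydak and Lang \cite{BDL} use in wreath products, with binary digits in the role of lamps. The distortion of $\langle t\rangle$ makes distant digits cheap to change.

\begin{prop}\label{prop:BG}
The Baumslag--Gersten one-relator group has asymptotic dimension $2$ and infinite Assouad--Nagata dimension.
\end{prop}

\begin{proof}
The group $\BG$ is an HNN extension, with stable letter $b$, of
\[B=\langle a,t\rangle=\Z[1/2]\rtimes\Z,\qquad (v,h)(v',h')=(v+2^hv',h+h'),\]
where $a=(1,0)$ and $t=(0,1)$. So it is not virtually free, and $\asdim\BG\geq2$ by Theorem~\ref{thm:quoted}(3). One-relator groups have asymptotic dimension at most $2$ by \cite{Tse}, so equality holds. Below, lengths are taken with respect to $\{a,t,b\}$.

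For $v\in\Z[1/2]$, let $\wt(v)$ be the least number of terms in an expression of $v$ as a sum of numbers $\pm2^k$ with $k\in\Z$. We claim that
\begin{equation}\label{eq:wt}
|a^N|\geq\wt(N)\qquad\text{for all }N\in\Z.
\end{equation}
Define $\ell(v,h)=\max\{\wt(v),\wt(h)\}$ on $B$. The function $\wt$ is subadditive and invariant under multiplication by $2$, so $\ell(gg')\leq\ell(g)+\ell(g')$. Also $\ell(a^N)=\ell(t^N)=\wt(N)$.

Suppose that $g\in B$ equals $g_0b^{\epsilon_1}g_1\cdots b^{\epsilon_n}g_n$, with $g_i\in B$ and $\epsilon_i=\pm1$. If $n\geq1$, Britton's lemma provides a subproduct $ba^Mb^{-1}$ or $b^{-1}t^Mb$. Replace it by $t^M$ or $a^M$ respectively, and multiply the result with its two neighbors. This lowers $n$ without increasing $\sum\ell(g_i)$. By induction, $\ell(g)\leq\sum\ell(g_i)$. Since $\ell(a^{\pm1})=\ell(t^{\pm1})=1$, applying this to a geodesic word for $a^N$ proves \eqref{eq:wt}.

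Next we bound $\wt$ from below. For $v\in\Z[1/2]$, let $J(v)$ be the set of $k$ such that the digits in positions $k$ and $k+1$ of the $2$--adic expansion of $v$ differ. Adding $\pm2^k$ flips one interval of digits, possibly infinite, and so changes $J(v)$ by at most two elements. Hence $|J(v)\triangle J(v')|\leq2\wt(v-v')$. For a finite set $I$ of non-negative integers put $N_I=\sum_{i\in I}4^i$. Then $J(N_I)$ is the disjoint union of the pairs $\{2i-1,2i\}$ with $i\in I$. Together with \eqref{eq:wt}, this gives
\[d(a^{N_I},a^{N_{I'}})\geq|I\triangle I'|.\]

Fix $n$. For $p\in\{0,\dots,R\}^n$ let
\[I(p)=\{(j-1)R+i: 1\leq j\leq n,\ 0\leq i<p_j\},\qquad\Phi(p)=a^{N_{I(p)}}.\]
Since $|I(p)\triangle I(q)|=\|p-q\|_1$, the grid $\Phi$ has width at least $R$. If $\|p-q\|_1=1$, then $\Phi(p)^{-1}\Phi(q)=a^{\pm4^i}$ for some $i<nR$, and
\[a^{4^i}=t^{2i}at^{-2i},\qquad t^{2i}=ba^{2i}b^{-1}.\]
Already in $B$, the element $a^{2i}$ has length $O(\log(i+2))$. So the mesh is $O(\log(nR+2))$. Letting $R\to\infty$, Lemma~\ref{lem:grid} gives $\AN\BG\geq n$ for every $n$.
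\end{proof}

The second group is a fiber product. The lower bound on its word metric in terms of area is a standard estimate (compare \cite{OS}), which we reprove in the form we need.

\begin{prop}\label{prop:sub}
There is a hyperbolic group $\Gamma$ such that $\Gamma\times\Gamma$, which has finite Assouad--Nagata dimension, contains a finitely presented subgroup of infinite Assouad--Nagata dimension.
\end{prop}

\begin{proof}
The Rips construction \cite{Rip} gives a hyperbolic group $\Gamma$ generated by $x,y,u_1,u_2$, and an epimorphism $\pi\colon\Gamma\to\Z^2$ with $\pi(x)=e_1$, $\pi(y)=e_2$ and $\ker\pi=\langle u_1,u_2\rangle$. Every hyperbolic group embeds quasi-isometrically in a finite product of trees \cite{BDS}, so $\AN(\Gamma\times\Gamma)<\infty$. Let
\[A=\{(g,g')\in\Gamma\times\Gamma:\pi(g)=\pi(g')\}.\]
The 1-2-3 theorem \cite{BBMS} states that such a fiber product is finitely presented when $\Gamma$ is finitely presented, the kernel is finitely generated, and the quotient is of type $F_3$. So $A$ is finitely presented. We use the generators $(x,x)$, $(y,y)$, $(u_i,1)$ and $(1,u_i)$, and write $|\cdot|_A$ for word length in $A$.

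Let $v$ be a word in the generators of $\Gamma$ with $\pi(v)=0$, and write $|v|$ for its number of letters. Deleting the letters $u_i^{\pm1}$ gives a closed path in the square lattice. Let $\alpha(v)$ be the sum, over all unit squares, of the absolute value of the winding number of this path. The function $\alpha$ is subadditive, and is unchanged by inversion, conjugation and free reduction. Since $\Gamma$ has a linear isoperimetric inequality, there is $C>0$ such that $\alpha(v)\leq C|v|$ whenever $v=1$ in $\Gamma$.

Suppose that $(v,1)$ has length $l$ in $A$. The two coordinates of a geodesic word for it are words $z,z'$ of length at most $l$ that trace the same lattice path, with $z=v$ and $z'=1$ in $\Gamma$. Therefore
\begin{equation}\label{eq:area}
\alpha(v)\leq\alpha(vz^{-1})+\alpha(z')\leq C|v|+2C\,|(v,1)|_A.
\end{equation}

Fix $n$ and let $R=k^2$. In what follows, implied constants depend on $n$ but not on $k$. For $0\leq i<k$ and $0\leq j\leq k$ define an element of the free group on $x,y$ by
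\[v(ik+j)=[x^k,y^i]\;y^i[x^j,y]y^{-i}.\]
The two descriptions of $v((i+1)k)$ agree, because $[x^k,y^{i+1}]=[x^k,y^i]\,y^i[x^k,y]y^{-i}$. For $j<k$, the identity $[x^{j+1},y]=x^j[x,y]x^{-j}[x^j,y]$ gives
\[v(ik+j)^{-1}v(ik+j+1)=h[x,y]h^{-1},\qquad h=y^i[x^j,y]^{-1}x^j.\]
Here $\pi(h)=(j,i)$, and both $h$ and $v(ik+j)$ have length $O(k)$. Since $v(0)=1$, it follows that for $0\leq r\leq R$ the path $v(r)$ winds once around each of the first $r$ unit squares of $[0,k]^2$, counted row by row, and around no others.

For $p\in\{0,\dots,R\}^n$ put
\[V(p)=\prod_{j=1}^{n}x^{jk}\,v(p_j)\,x^{-jk},\qquad\Phi(p)=(V(p),1)\in A.\]
The word $V(p)$ has length $O(k)$. Its factors wind around disjoint sets of unit squares, so $\alpha(V(p)^{-1}V(q))=\|p-q\|_1$. By \eqref{eq:area}, the width of $\Phi$ is at least $k^2/(2C)-O(k)$.

If $\|p-q\|_1=1$, then $V(p)^{-1}V(q)=g[x,y]^{\pm1}g^{-1}$ for a word $g$ in $x,y$ of length $O(k)$. Hence
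\[\Phi(p)^{-1}\Phi(q)=(g,g)\,([x,y],1)^{\pm1}\,(g,g)^{-1},\]
and the mesh of $\Phi$ is $O(k)$. Letting $k\to\infty$, Lemma~\ref{lem:grid} gives $\AN A\geq n$ for every $n$.
\end{proof}

\end{document}
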